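\documentclass[letterpaper,11pt]{amsart}
\usepackage[margin=1.2in]{geometry}
\usepackage{amsmath,amsthm,amssymb}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}
\numberwithin{equation}{section}

\def\Z{{\mathbb Z}}\def\Q{{\mathbb Q}}\def\C{{\mathbb C}}
\def\A{{\mathbb A}}\def\P{{\mathbb P}}\def\Gm{{\mathbb G}_m}
\def\O{\mathcal{O}}\def\J{\mathcal{J}}\def\cA{\mathcal{A}}
\def\cF{\mathcal{F}}\def\cH{\mathcal{H}}\def\cN{\mathcal{N}}\def\cV{\mathcal{V}}
\def\fm{\mathfrak{m}}\def\fa{\mathfrak{a}}\def\fb{\mathfrak{b}}
\def\e{\varepsilon}\def\D{\Delta}\def\de{\partial}\def\rat{\dashrightarrow}
\DeclareMathOperator{\Spec}{Spec}\DeclareMathOperator{\Proj}{Proj}
\DeclareMathOperator{\Pic}{Pic}\DeclareMathOperator{\Cl}{Cl}
\DeclareMathOperator{\Aut}{Aut}\DeclareMathOperator{\Bir}{Bir}
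\DeclareMathOperator{\Sing}{Sing}\DeclareMathOperator{\Jac}{Jac}
\DeclareMathOperator{\val}{val}\DeclareMathOperator{\lct}{lct}
\DeclareMathOperator{\ch}{ch}\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\Sym}{Sym}

\begin{document}

\title{Birational rigidity of Fano hypersurfaces after stabilization}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $X\subset\P^N$ be a hypersurface of degree $N$, either smooth or with singularities that are small compared to $N$. For $N$ large with respect to $m$, we describe the Mori fiber spaces birational to any rationally connected fibration over $X$ of relative dimension $m$. No generality assumption is made on $X$ or on the fibration. It follows that no such fibration is rational, that $X\times\P^m$ determines $X$ birationally, and that every birational automorphism of $X\times\P^m$ preserves the projection to $X$.
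\end{abstract}

\maketitle

\section{Introduction}

Among the methods that prove irrationality, birational rigidity has the merit of applying to each member of a family. The work begun by Iskovskikh and Manin \cite{IM71} and completed by de Fernex \cite{dF13} shows that every smooth hypersurface of degree $N\ge4$ in $\P^N$ is birationally superrigid. De Fernex then extended this to singular hypersurfaces, using the following notion.

\begin{defi}[\cite{dF17}]
A point $P$ of a hypersurface $X$ is a \emph{singularity of type $(\delta,\nu)$}, with $\delta\ge-1$ and $\nu\ge1$, if $\dim_P\Sing X\le\delta$ and, on a general linear section $X'\ni P$ of codimension $\min\{\delta+2,\dim X\}$, the ideal $\fm_P^{\nu-1}$ lies in the integral closure of $\Jac_{X'}$.
\end{defi}

Smooth points have type $(-1,1)$, and ordinary points of multiplicity $\nu$ have type $(0,\nu)$.

\begin{thm}[\cite{dF17}]\label{t:dF}
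A hypersurface of degree $N$ in $\P^N$ whose points are of type $(\delta,\nu)$, with $2\delta+\nu+7\le2(N+1)/\sqrt N$, is birationally superrigid.
\end{thm}

Later work treats complete intersections and points of high multiplicity \cite{Suz17,Zhu20,LZ21}. These theorems say nothing about $X\times\P^m$. Such a product carries a great many Mori fiber structures, so it lies outside the usual scope of the method of maximal singularities. In Pukhlikov's theorem on products \cite{Puk05}, all the factors are superrigid and general.

Degeneration methods do prove stable irrationality, but for very general hypersurfaces, or for those with a suitable specialization \cite{CP16,Tot16,Sch19}. This restriction is a real one: Tschinkel and Zhang have found smooth cubic threefolds that are stably rational \cite{TZ26}. The closest result we know that holds for every member of a family of Fano hypersurfaces concerns a single stabilization: the product of any smooth cubic threefold with $\P^1$ is irrational \cite{GX26}.

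The purpose of this paper is to show that rigidity survives any given number of stabilizations, once the dimension is large. By a \emph{rationally connected fibration} $Y\rat X$ we mean a dominant rational map whose general fiber, after resolving the map, is irreducible and rationally connected. Mori fiber spaces are projective, $\Q$-factorial and terminal.

\begin{thm}\label{t:main}
For every $m\ge0$ there is $\gamma_m>0$ with the following property. Let $X\subset\P^N$ be any hypersurface of degree $N$ whose points are of type $(\delta,\nu)$, where
\[
\delta+\nu+2\le\gamma_mN.
\]
Let $f\colon Y\to S$ be a Mori fiber space, and let $\pi\colon Y\rat X$ be a rationally connected fibration of relative dimension at most $m$. Then either $\pi$ factors rationally through $f$, or $(\pi,f)\colon Y\rat X\times S$ is birational.
\end{thm}

We call $f$ \emph{vertical} in the first case and \emph{split} in the second. The two projections of $X\times\P^m$ show that both occur. For $N$ large in terms of $m$, the hypothesis holds for all smooth hypersurfaces and for all the hypersurfaces of Theorem~\ref{t:dF}. In the three corollaries below, $X$ and $m$ are as in Theorem~\ref{t:main}.

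\begin{cor}\label{c:irr}
No rationally connected fibration over $X$ of relative dimension at most $m$ has rational total space. In particular, $X\times Z$ is irrational for every variety $Z$ of dimension at most $m$.
\end{cor}

\begin{cor}\label{c:cancel}
Every birational map $X\times\P^m\rat Z\times\P^m$, with $Z$ any variety, lies over a birational map $X\rat Z$.
\end{cor}

\begin{cor}\label{c:bir}
$\Bir(X\times\P^m)=\Bir\big(\P^m_{\C(X)}\big)\rtimes\Aut(X)$.
\end{cor}

The constants $\gamma_m$ are not effective. Since they depend on $m$, we do not prove that a fixed $X$ is stably irrational.

The proof follows a chain of Sarkisov links. A link can forget the map to $X$ only by passing through a Fano variety that is fibered over $X$. We show that such a variety is defined over a subalgebra of the coordinate ring of $X$ generated by boundedly many forms of bounded degree. It therefore extends over $\P^N$, and there its structure can be read off from the degree of the equation of $X$. The tools are Birkar's theorems on Fano type fibrations, the small subalgebras of Ananyan and Hochster, and a generation theorem for adjoint sheaves on $X$ with bounds independent of $N$ (Theorem~\ref{t:gen}).

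The corollaries are proved in Section~\ref{s:cor}. Sections~\ref{s:FT} and~\ref{s:sing} collect what we need about Fano type varieties and about divisors on $X$. Section~\ref{s:adj} contains the generation theorem. Descent to small subalgebras is introduced in Section~\ref{s:small} and established for fibrations in Section~\ref{s:fib}. Theorem~\ref{t:main} is proved in the last section.

We work over $\C$. Throughout, $X=\{F=0\}\subset\P^N$ has degree $N$ and points of type $(\delta,\nu)$, $n=N-1$, and $H$ is the hyperplane class. Each statement about $X$ is asserted for $(\delta+\nu+2)/N$ small enough in terms of the constants fixed in that statement, and $o(1)$ denotes a quantity tending to zero with this ratio. \emph{Bounded} means bounded in terms of the fixed constants, independently of $N$ and $X$.

\section{Proofs of the corollaries}\label{s:cor}

We will see in Corollary~\ref{c:base} that $X$ is birationally superrigid. In particular it is irrational, so a Mori fiber space with rational fibers is never split.

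\begin{proof}[Proof of Corollary~\ref{c:irr}]
Suppose that the total space is birational to $(\P^1)^k$. Each projection $(\P^1)^k\to(\P^1)^{k-1}$ is then vertical. Hence the map to $X$ is independent of every coordinate, which is absurd. For the last assertion, note that $Z$ is rationally connected if $X\times Z$ is rational.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{c:cancel}]
We may take $m>0$ and $Z$ smooth and projective. Then $Z\times\P^m\to Z$ is vertical, so $\C(X)\subset\C(Z)$. This extension is algebraic, and $\C(X)$ is algebraically closed in $\C(X\times\P^m)$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{c:bir}]
Apply Corollary~\ref{c:cancel} with $Z=X$, and use $\Bir(X)=\Aut(X)$.
\end{proof}

\section{Varieties of Fano type}\label{s:FT}

We write $a_v(V,\D)$ for the log discrepancy of a divisorial valuation $v$, and $a_E(V,\D)$ when $v=\val_E$. A pair is \emph{$\e$-lc} if $a_E\ge\e$ for all prime divisors $E$ over $V$. We always take $0<\e\le1/2$. In a \emph{sub-pair}, $\D=\D^+-\D^-$ may have a negative part. For multiplier ideals and vanishing theorems we refer to \cite{Laz04}.

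A normal projective variety $V$ is of \emph{$\e$-Fano type} if there is an $\e$-lc pair $(V,\D)$ with $\D$ big and $K_V+\D\sim_\Q0$. This property is preserved by birational contractions, including small modifications. By \cite{BCHM}, a small $\Q$-factorialization of $V$ is a Mori dream space. Perturbing $\D$ gives an $\e/2$-lc pair $(V,\D_0)$ with $-(K_V+\D_0)$ ample. A \emph{terminal model} of such a pair is a $\Q$-factorial model extracting exactly the exceptional divisors with $a_E(V,\D_0)\le1$. It is terminal and of $\e/2$-Fano type.

We use two theorems of Birkar.

\begin{thm}\label{t:bdd}
Fix $d,r,\e$. Let $(V,\D)$ be a projective $\e$-lc pair of dimension at most $d$, and let $f\colon V\to Z$ be a contraction with $-K_V$ big over $Z$ and $K_V+\D\sim_\Q f^*L$. Let $M$ be very ample on $Z$, with $M^{\dim Z}\le r$ and $M-L$ ample. Then $V$ has a projective embedding in which $V$, $K_V$, $\D$ and $f^*M$ have bounded degree. There is a bounded $C$ such that
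\[
v(\Theta)\le C\deg(\Theta)\,a_v(V,\D)
\]
for all $v$ and all $\Q$-Cartier $\Theta\ge0$. If $Z$ is a point, then $|-kK_V|$ is birational for a bounded $k$.
\end{thm}

The first assertion is \cite[Theorem~1.3]{Bir22}, applied after adding to $\D$ half of a general member of $|f^*M|$. The second is \cite[Theorem~1.8]{Bir21}. The third is \cite[Theorem~1.2]{Bir19}, applied to the anticanonical model.

If $Z$ is a point and $\Theta$ has bounded degree, then $\O_V(c)(-\Theta)$ is ample for a bounded $c$. To see this, choose $\Theta'\ge0$ such that $\Theta+\Theta'$ is equivalent to a bounded multiple of the hyperplane class, and apply the cone theorem to the klt pair $(V,\D+t\Theta')$, with $1/t$ bounded.

\begin{thm}[{\cite[Theorem~1.1]{Bir23}}]\label{t:base}
Fix $m,\e$. There is $\e'>0$ with the following property. Let $(V,\D)$ be a projective $\e$-lc pair, and let $f\colon V\to G$ be a contraction of relative dimension at most $m$, with $-K_V$ big over $G$ and $K_V+\D\sim_\Q f^*L$. Then for every prime divisor $D$ over $G$,
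\[
b_D:=\inf\{a_E(V,\D)/k \mid \val_E|_{\C(G)}=k\val_D,\ k\ge1\}\ge\e'.
\]
\end{thm}

By the canonical bundle formula \cite{Amb04}, the $b_D$ are the log discrepancies of a generalized pair on $G$ with log canonical class $L$. Hence $b_D\le a_D(G)$ if $G$ is $\Q$-factorial. Moreover, for each ample $\Q$-divisor $M$ there is a pair $(G,\D_G)$ with
\begin{equation}\label{eq:base}
K_G+\D_G\sim_\Q L+M,\qquad \e'/2\le a_D(G,\D_G)\le b_D\quad\text{for all }D.
\end{equation}
The same formula shows that $L-K_G$ is pseudoeffective. For this it is enough that $\D\ge0$ and that the pair is klt on the generic fiber.

The next two lemmas say that boundedness tolerates a small error in the Calabi--Yau condition.

\begin{lem}\label{l:open}
Fix $m,\e$, and let $q$ be large enough. Let $(Z,\D)$ be a projective $\Q$-factorial $\e$-lc pair of dimension at most $m$. If $L=K_Z+\D$ is pseudoeffective and $-K_Z-qL$ is big, then $Z$ is of $\e/2$-Fano type.
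\end{lem}

\begin{proof}
We argue by induction on the dimension. Both $\D$ and $\D-qL$ are big. Let $t\in(0,1]$ be the least number such that $K_Z+t\D$ is pseudoeffective. A minimal model $Z'$ of $(Z,t\D)$ has a contraction $g\colon Z'\to Z''$ with $\dim Z''<\dim Z$ and $K_{Z'}+t\D\sim_\Q g^*L''$, where $L''$ is ample. On $Z'$ we have $L\sim_\Q g^*L''+(1-t)\D$. Therefore $1-t<1/q$, and $\D\sim_\Q q\,g^*L''+\Theta$ with $\Theta\ge0$.

By Theorem~\ref{t:bdd} on the general fiber, the boundary $(t-\tau)\D+\tau\Theta$ is effective and klt there for some $\tau>0$ depending only on $m,\e$. So $(1-\tau q)L''-K_{Z''}$ is pseudoeffective. Apply \eqref{eq:base} with $M=L''$, and then the induction hypothesis to a small $\Q$-factorialization of $Z''$. We find that $Z''$ is of $\e'/4$-Fano type. It is thus bounded, and $L''$ has bounded degree because $-K_{Z''}-L''$ is big. Hence Theorem~\ref{t:bdd} applies to $(Z',t\D)\to Z''$.

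Write $\D/q\sim_\Q L+\Theta'$ on $Z$, with $\Theta'\ge0$. The pair $(Z,(1-1/q)\D+\Theta')$ has trivial log canonical class, so it is crepant to its image on $Z'$. There $\deg\Theta'=O(1/q)$, and hence the pair is $\e/2$-lc for large $q$.
\end{proof}

\begin{lem}\label{l:sub}
Fix $m,\e$, and let $q$ be large enough. Let $S$ be of Fano type and of dimension at most $m$. Let $\D,\Xi\ge0$ be such that $(S,\D-\Xi)$ is an $\e$-lc sub-pair with $K_S+\D-\Xi\sim_\Q0$. If $-K_S-q\,\Xi$ is pseudoeffective, then all coefficients of $\Xi$ are less than $1$.
\end{lem}

\begin{proof}
We may assume that $S$ is $\Q$-factorial. Let $S'$ be a $(-K_S)$-minimal model, and let $\mu\colon Z\to S'$ be a $\Q$-factorial model extracting the divisors with $a_E(S')\le1$. Then $Z\rat S$ is a birational contraction. Write $K_Z+B=\mu^*K_{S'}=-J$, where $J$ is big and semiample. Let $B'$ be obtained from $B$ by truncating the coefficients at $1-\e$.

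The sub-pair remains $\e$-lc on $S'$, so $a_E(S')+\val_E(\Xi)\ge\e$ for all $E$. Thus $0\le B-B'\le\mu^*\Xi$. For general $J'\sim_\Q(1+1/q)J$, the pair $(Z,B'+J')$ is $\e$-lc. Its log canonical class $L=J/q-(B-B')$ is pseudoeffective, and $-K_Z-\frac q2L$ is big. By Lemma~\ref{l:open}, $Z$ is of $\e/2$-Fano type, and hence so is $S$. Theorem~\ref{t:bdd} now bounds $q\deg\Xi$.
\end{proof}

\section{Singularities of divisors on $X$}\label{s:sing}

By \cite[Lemma~5.1]{dF17}, $\Cl(X)=\Z H$. We say that a divisor $\D\sim_\Q eH$ has \emph{degree} $e$. An effective $\Q$-divisor of degree $e$ has multiplicity at most $e$ along every subvariety of dimension at least $\delta+2$ \cite[Proposition~5]{Puk02}.

Part (iii) of the next lemma combines the use of Mather discrepancies and Nadel vanishing in \cite{dF17} with the counting argument of \cite{Zhu20}.

\begin{lem}\label{l:count}
Fix $\kappa\in(0,1]$.
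\begin{enumerate}
\item[(i)] The minimal log discrepancy of $X$ at each closed point is at least $n-\nu+1$.
\item[(ii)] If $\fa$ is generated by at least $N/2$ independent linear forms, then $\lct(X,\fa)\ge N/4$.
\item[(iii)] Let $\D\ge0$ have degree at most $2$. If $(X,(1+\kappa)\D)$ is klt outside a set of dimension $\delta+5$, then $(X,\D)$ is lc.
\end{enumerate}
\end{lem}

\begin{proof}
Fix $P\in X$, and cut by $j=\delta+5$ general hyperplanes through $P$. The section $X'$ has dimension $n'=n-j$ and is smooth away from $P$. By \cite[Proposition~2.2]{dF17}, $\fm_P^{\nu-1}\subset\overline{\Jac_{X'}}$. For $v$ centered at $P\in X'$, the Mather log discrepancy $\hat a_v=a_v(X')+v(\Jac_{X'})$ is at least $n'v(\fm_P)$. It equals the log discrepancy of the restriction $v_0$ of $v$ along a general projection to $\A^{n'}$ \cite[4.5, 4.6]{dF17}. Hence
\begin{equation}\label{eq:Mather}
a_v(X')\ge\big(1-(\nu-1)/n'\big)\,\hat a_v.
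\end{equation}
Inversion of adjunction \cite{EM04} gives (i).

For (ii), suppose that the forms vanish at $P$. At least $N/2-j$ of them can be included among affine coordinates on the span of $X'$. The sheaf $\Omega^{n'}_{X'}$ is generated by wedge products that omit one coordinate, so $\hat a_v\ge(N/2-j-1)v(\fa)$. The same bound holds at smooth points of $X'$. Now use \eqref{eq:Mather} and inversion of adjunction.

For (iii), suppose that $(X,\D)$ is not lc at $P$. The ideal $\J=\J(X',(1+\kappa)\D|_{X'})$ has finite cosupport. By Nadel vanishing, its colength is at most
\[
h^0(\O_{X'}(j+4))\le\binom{N+4}{j+4}=e^{o(1)N}.
\]
Some $v$ centered at $P$ has $v(\D|_{X'})>a_v(X')$, and then $v(\J)>\kappa\hat a_v/2$. So the same bound holds for the colength of the ideal $\{v_0>\kappa\hat a_v/2\}$ on $\A^{n'}$. This ideal has log canonical threshold at most $2/\kappa$, and so does any monomial initial ideal of it. Thus there are weights $w_i\ge0$ with sum $n'$ for which every monomial in the initial ideal has weight at least $\kappa n'/2$. Half of the weights are at most $2$. The squarefree monomials in $\lfloor\kappa n'/5\rfloor$ of the corresponding variables lie outside the initial ideal. Its colength is therefore at least $2^{\lfloor\kappa n'/5\rfloor}$, a contradiction.
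\end{proof}

For a general $p\in\P^N$, let $X_p=X\cap\{\de_pF=0\}$ be the polar divisor. It is smooth outside $\Sing X$, and $\de_p$ is a section of $T_X(-1)$ along it. The following is a variant of Zak's tangency argument.

\begin{lem}\label{l:polar}
Let $D=\{g=0\}\subset X$ be a prime divisor. Then $\de_pg$ vanishes on no component of $D\cap X_p$. On a suitable resolution of $D$, let $\cN_D$ be the line bundle quotient of $T_X$, defined over $X_{\rm reg}$, that is generically the normal bundle. Then $\cN_D\cdot H^{n-2}\ge0$.
\end{lem}

\begin{proof}
The pairs $(x,p)$ with $x\in D\cap X_{\rm reg}$ and $p\in T_xX$ form an irreducible variety dominating $\P^N$, and $\de_pg(x)$ does not vanish identically on it. This proves the first assertion. A general surface section of $D$ avoids $\Sing X$. The polar $X_p$ cuts on it a curve of class $(N-1)H$, and $\de_p$ gives a section of $\cN_D(-1)$ that is nonzero on each component of this curve.
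\end{proof}

\begin{prop}\label{p:lct}
Fix $\e$, and let $\D\ge0$ have degree at most $1$.
\begin{enumerate}
\item[(i)] For all $v$ we have $v(\D)\le(1+o(1))\,a_v(X)$.
\item[(ii)] If the coefficients of $\D$ are at most $1-\e$, then $v(\D)\le(1-\e/10)\,a_v(X)$.
\item[(iii)] If in addition $\deg\D<1$, then $a_E(X,\D)>1$ for every exceptional $E$.
\end{enumerate}
\end{prop}

\begin{proof}
Part (i) follows from the multiplicity bound and Lemma~\ref{l:count}(iii).

Write $a=a_v(X)$. We claim that $v(D)\le\frac45ea$ for every prime divisor $D=\{g=0\}$ of degree $e\ge2$. By Lemma~\ref{l:count}(iii), it suffices to show that $v(D)\le\frac34ea$ when the center of $v$ has dimension at least $\delta+6$. By Bertini's theorem, such a $v$ induces a valuation $v'$ on $X_p$ with log discrepancy $a$, with $v'(g)=v(g)$, and with center of dimension at least $\delta+5$. A regular vector field on $X$ lowers $v$ by at most $a$, so $v'(\de_pg)\ge v(g)-a$.

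By Lemma~\ref{l:polar}, the ideal $\fa=(g^{e-1},(\de_pg)^e)$ defines a complete intersection of codimension two in $X_p$. By \cite[Proposition~2.1]{Suz17}, its multiplicity is at most $e^2(e-1)^2$ along any fourfold in $X_p$ that avoids $\Sing X_p$. The same bound then holds at a general point of the center of $v'$. Restricting to a general surface and using \cite[Theorem~0.1]{dFEM}, we get $\lct(\fa)\ge2/(e(e-1))$ there. Hence
\[
\min\{(e-1)v(g),\,e(v(g)-a)\}\le e(e-1)a/2.
\]
This gives $v(g)\le(e+1)a/2\le\frac34ea$, and proves the claim.

Apply the claim to a general form of degree $e+1$ in the ideal $(\ell_1^e,\ell_2^e)$, where $\ell_1,\ell_2$ are independent linear forms, and let $e\to\infty$. It follows that at most one hyperplane section has value greater than $\frac45a$. Therefore
\[
v(\D)\le\big((1-\e)(1+o(1))+\tfrac45\e\big)a,
\]
which gives (ii).

If the center of $E$ has dimension at least $\delta+2$, then (iii) follows from the multiplicity bound. Otherwise $a_E(X)\ge n/2$. Indeed, the minimal log discrepancy at the generic point of a subvariety is its value at a general closed point minus the dimension, and Lemma~\ref{l:count}(i) applies. Now (ii) gives $a_E(X,\D)\ge\e n/20>1$.
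\end{proof}

\begin{cor}\label{c:base}
The hypersurface $X$ is terminal and birationally superrigid. For fixed $\e$, every birational map $V\rat X$ from a variety of $\e$-Fano type is an isomorphism in codimension one.
\end{cor}

\begin{proof}
The first assertion follows from Proposition~\ref{p:lct}(iii) and the Noether--Fano inequality. For the second, we may replace $V$ by a terminal model. A $K_V$-minimal model program ends with $X$, so $V\rat X$ is a birational contraction. Choose an $\e/4$-lc boundary $\D\sim_\Q-K_V$ that contains a small multiple of a general hyperplane section of $X$. Push it forward to $X$ and remove this hyperplane. Any divisor contracted by $V\rat X$ has log discrepancy at most $1$ for the resulting pair, against Proposition~\ref{p:lct}(iii).
\end{proof}

Through a general point of $X$ there is a rational curve of degree at most two, by specialization from the general hypersurface \cite[V.4]{Kol96}. Its strict transform on a resolution is free, so it has anticanonical degree at least two. As $X$ is terminal, the curve is a conic in $X_{\rm reg}$ with trivial normal bundle. We denote by $Q$ a very general member of such a family of conics. It avoids any given subset of codimension two.

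\section{Adjoint sheaves}\label{s:adj}

An integral divisor $L$ on a smooth projective variety $Y$ is \emph{adjoint} if $L\sim_\Q K_Y+B$, where $(Y,B)$ is klt with simple normal crossings. Given a surjective morphism $\pi\colon Y\to X$, put
\[
E=\big(\pi_*\O_Y(L)\big)^{**}(1).
\]
Castelnuovo--Mumford regularity generates $\pi_*\O_Y(L)$ only after a twist of order $N$. We need a twist that is independent of $N$.

\begin{thm}\label{t:gen}
If $\rk E$ and the degree of $c_1(E)$ are bounded above, then there is a bounded $t$ such that $E(t)$ is generated by global sections in codimension one.
\end{thm}

\begin{lem}\label{l:nef}
The sheaf $E$ is nef on $Q$ and on a general surface section $X_2$ of $X$.
\end{lem}

\begin{proof}
By the cyclic covering construction, $E$ is a direct summand of $(p_*\omega_{Z/X})^{**}$ for some smooth projective $Z$ and surjective $p\colon Z\to X$. We may assume that $E$ is this sheaf. Let $U\subset X_{\rm reg}$ be the open set over which $p$ is smooth. We use three standard facts.

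First, on a suitable alteration $X'\to X$, the Hodge bundle $E|_U$ has a nef canonical extension $\cH$. The Hodge norm on $\cH$ has at most logarithmic singularities \cite{Kaw81}. Second, along a dense open subset of a divisor $D=\{t=0\}$ in $X\setminus U$, the sheaf $E$ is the upper canonical extension \cite{Kol86}. That is, it has a local frame $e_i$ such that the $t^{w_i}e_i$ form a frame of $\cH$, with rational $0\le w_i<1$. Third, where $E$ is locally free, the logarithm of the Hodge norm is plurisubharmonic on the total space of $E^*$ \cite{HPS}.

Let $\iota\colon C\to X$ be the normalization of $Q$ or of a curve in $X_2$, and let $\xi\subset\iota^*E^*$ be a line subbundle. We show that $\deg\xi\le0$. If $C$ meets $U$, then $\xi$ maps nontrivially to $\cH^*$ on a cover of $C$, because its sections have locally bounded norm. So $\deg\xi\le0$.

Otherwise $\iota(C)=D\cap X_2$ for a divisor $D$ as above. At a general $z\in C$, extend a generator of $\xi$ along a disc transverse to $D$, with coordinate $\tau$. As a section of $\cH^*$, the extension has a leading term $\tau^wh$ with $h\ne0$ and $0\le w<1$. Since $w<1$, the vector $h$ does not depend on the extension. It is homogeneous of degree $w$ in the normal vector of the disc. For sufficiently divisible $k$, we obtain a nonzero rational map
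\begin{equation}\label{eq:lead}
\xi^{k}\otimes\cN_D^{kw}\rat\Sym^k\cH^*
\end{equation}
on a cover of $C$.

This map is regular over every $z_0\in C$. To see this, trivialize $E$ and choose coordinates near $\iota(z_0)$. Take a constant vector $u$ that generates $\cN_D$ at $z_0$, and a local generator $\xi(z)$ of $\xi$. The logarithm of the norm of the vector $\xi(z)$ at the point $\iota(z)+\tau u$ is subharmonic in $\tau$ and uniformly bounded above. For general $z$ it has Lelong number $w$ at $\tau=0$. By the Schwarz lemma, the norm is $O(|\tau|^w)$, uniformly in $z$. Pull the $(z,\tau)$-bidisc back to $X'$ and resolve. The meromorphic section $\xi(z)^k/\tau^{kw}$ of $\Sym^k\cH^*$ has bounded Hodge norm, so it is holomorphic. Its restriction to the strict transform of $\{\tau=0\}$ is \eqref{eq:lead}.

Since $\cH$ is nef, we conclude from Lemma~\ref{l:polar} that $\deg\xi\le-w\deg\cN_D|_C\le0$.
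\end{proof}

The next proof uses tilt stability on $\P^3$. The idea of destabilizing a sheaf supported on a surface of large degree comes from \cite{FT21}, and the use of Harder--Narasimhan polygons from \cite{FL21}.

\begin{lem}\label{l:surface}
Fix $r,c$. Let $i\colon\Sigma\hookrightarrow\P^3$ be a smooth surface of sufficiently large degree $d$ with $\Pic\Sigma=\Z H$. Let $E$ be a nef bundle on $\Sigma$ of rank $r$, with $c_1(E)=cH$. Then $E(t)$ is globally generated outside a finite set, for a bounded $t$.
\end{lem}

\begin{proof}
We first recall the facts we need \cite{BMT,BMS}. For an object of the tilted heart $\mathrm{Coh}^\beta(\P^3)$ and for $\alpha>0$, put
\[
x=\ch_1^\beta,\qquad y=\ch_2^\beta-\tfrac{\alpha^2}2\ch_0,\qquad z=\ch_3^\beta.
\]
Its slope is $s=y/x$. A semistable object of finite slope stays semistable on the semicircle through $(\beta,\alpha)$ with center $\beta+s$. In particular, the Mumford slopes of its $\cH^0$ are at least the right endpoint of this semicircle, and those of its $\cH^{-1}$ are at most the left endpoint. Semistable objects satisfy
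\[
x^2-2\ch_0\ch_2^\beta\ge0,\qquad \alpha^2(x^2-2\ch_0\ch_2^\beta)+4(\ch_2^\beta)^2\ge6xz.
\]
The second inequality is Macr\`\i's theorem \cite{Mac14}, in the form given by \cite[Theorem~4.2]{BMS}. For $\alpha=1$ and $x>0$, the two together give
\begin{equation}\label{eq:BMT}
6z\le2x+4s^2x.
\end{equation}

\emph{Step 1.} Let $G$ be a torsion-free slope-semistable sheaf on $\Sigma$ with $c_1(G)/\rk G=\mu H$. Let $W$ be the semicircle with endpoints $\mu-d$ and $\mu$. We claim that $i_*G$ is semistable on and outside $W$.

It suffices to check this for $\beta=\mu-d/2$ and $\alpha>d/2$. The maximal destabilizing subobject $\cA$ is a sheaf, and its semicircle has diameter greater than $d$. The Mumford slopes of $\cA$ are at least the right endpoint. The kernel of the sheaf map $\cA\to i_*G$ is $\cH^{-1}$ of the quotient. The factors of the quotient have smaller slope than $\cA$, so this kernel is torsion-free with slopes at most the left endpoint. Multiplication by the equation of $\Sigma$ maps $\cA(-d)$ to the kernel, and is therefore zero. Thus $\cA$ is a subsheaf of $i_*G$, and it does not destabilize.

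At a point inside $W$, the semicircles of the Harder--Narasimhan factors of $i_*G$ have their endpoints in $[\mu-d,\mu]$. Indeed, suppose that the first one ends to the right of $\mu$. It then leaves $W$, and outside $W$ we obtain a nonzero map to the semistable object $i_*G$ from a semistable object of greater slope. The last factor is treated symmetrically.

\emph{Step 2.} Fix $\alpha=1$ and $\beta=-B$, where $B=6(c^2+r)+3$. For a torsion-free sheaf $G$ on $\Sigma$, set
\[
\theta_G(u)=\max_{\cA\subset i_*G}\big(y(\cA)-ux(\cA)\big)=\sum_k x_k(s_k-u)_+,
\]
where the sum runs over the Harder--Narasimhan factors. This function is convex in $u$ and subadditive in exact sequences.

Let $\mu_1\ge\dots\ge\mu_r\ge0$ be the Mumford slopes of $E$, and put $b_j=\mu_j+B$. Define $\theta_0$ by the same sum, taken over the numerical classes of $\O(\mu_j)$ and $\O(\mu_j-d)[1]$. These classes have
\[
(x,y,z)=\Big(b_j,\frac{b_j^2-1}2,\frac{b_j^3}6\Big)\quad\text{and}\quad\Big(d-b_j,\frac{1-(d-b_j)^2}2,\frac{(d-b_j)^3}6\Big).
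\]
For each semistable piece of $E$, they have the same total $x$ and $y$ as that piece, and by Step~1 their slopes are the extreme ones allowed. Hence $\theta_E\le\theta_0$.

These classes satisfy $6z\ge2x+4s^2x-1$. Their total $z$ exceeds $z(i_*E)$ by $\frac d2\sum\mu_j^2-\ch_2(E)$. This is at most $c^2d$, because $c_2\le c_1^2$ for a nef bundle. Now $2\int(\theta_0-\theta_E)$ is the difference of the two sums $\sum x_ks_k^2$, so \eqref{eq:BMT} yields
\[
\int(\theta_0-\theta_E)\,du\le(c^2+r)d.
\]
On $[-d/3,1]$ the function $\theta_0$ is affine, so $\theta_0-\theta_E$ is concave and nonnegative there. It follows that
\begin{equation}\label{eq:theta}
\theta_E(1)\ge\sum_j\psi(b_j)-6(c^2+r),
\end{equation}
where $\psi(b)=(b^2-1)/2-b$ for $b\ge1+\sqrt2$, and $\psi(b)=0$ otherwise.

\emph{Step 3.} Let $\cA\subset i_*E$ be the part of slope greater than $1$. It is a sheaf; let $E'\subset E$ be its image. Then $\theta_{E'}(1)=\theta_E(1)$. By Step~1, $\theta_{E'}(1)\le\sum\psi(\mu_j'+B)$, where $\mu_j'\le\mu_j$ are the slopes of $E'$. If $\rk E'<r$ or $c_1(E')\ne cH$, this sum is at most $\sum\psi(b_j)-(B-2)$, against \eqref{eq:theta}. So $\cA\to E$ is onto outside a finite set.

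We have $\rk\cA\le x(\cA)\le y(\cA)\le\theta_0(0)$, where the first inequality follows from the Bogomolov inequality for each factor. So $\ch_0,\ch_1,\ch_2$ of $\cA$ are bounded. The torsion of $\cA$ injects into $i_*E$, and would contribute at least $d$ to $x(\cA)$ if it were nonzero. Thus $\cA$ is torsion-free, with bounded slopes.

By Maruyama's theorem \cite[Theorem~4.4]{Lan04}, the hull $\cA^{**}$ lies in a bounded family. The curves in the support of $\cA^{**}/\cA$ have bounded degree, so none of them lies on $\Sigma$. The map to $E$ therefore extends to $\cA^{**}|_\Sigma$, and a bounded twist of this sheaf is globally generated.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:gen}]
Let $X_1$ be a very general plane section of $X$. Blowing it up gives a morphism $q\colon\widetilde X\to\P^{N-3}$, with exceptional divisor $Z=X_1\times\P^{N-3}$. The fibers are the surface sections $X_2\supset X_1$. By the Noether--Lefschetz theorem and the two lemmas, there is a bounded $t$ such that $E(t)$ is generated in codimension one on the generic fiber. Every prime divisor of $X$ dominates $\P^{N-3}$, and $q^*\O(1)=H-Z$. So it suffices to show that a bounded twist of the reflexive sheaf $q_*E(t)$ is generically generated by global sections.

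Generic generation on $X_1$ and Cramer's rule embed $E|_{X_1}$ in $\O(t')^{\rk E}$, with $t'$ bounded. Hence $h^0(X_1,E(t))$ is bounded. Also, for $j>t+t'$ and any fiber $X_2$ over a point of codimension one, we have $H^0(X_2,E(t-j))=0$, since a section would vanish to infinite order along $X_1$. Griffiths vanishing for the nef bundle $E^*\otimes\det E$ gives $H^1(X_2,E(t-j))=0$ on the generic fiber, for a bounded $j>t+t'$. So $R^1q_*E(t)(-jZ)$ vanishes in codimension one. Therefore $q_*E(t)$ agrees in codimension one with $\cV_j$, where $\cV_i=q_*(E(t)|_{iZ})$.

There are exact sequences
\[
0\to H^0(X_1,E(t-i))\otimes\O(i)\to\cV_{i+1}\to\cV_i\to H^1(X_1,E(t-i))\otimes\O(i).
\]
In particular, the $\cV_i$ with $i\le j$ have bounded rank. Suppose that sections of a bounded twist form a generic basis of $\cV_i$. By Cramer's rule, the same holds for the kernel of the last map. These sections lift to $\cV_{i+1}$, because line bundles on $\P^{N-3}$ have no $H^1$. We conclude by induction on $i\le j$.
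\end{proof}

\section{Small subalgebras}\label{s:small}

Let $\C[x]=\C[x_0,\dots,x_N]$ and $R=\C[x]/(F)$.

\begin{lem}\label{l:AH}
Boundedly many forms of bounded degree lie in a subalgebra $A=\C[g_1,\dots,g_s]$, generated by boundedly many forms of bounded degree, with the following properties. Let $\Lambda\subset\P^N$ be a general linear space of dimension $s+4$.
\begin{enumerate}
\item[(i)] If $B$ is $\C[x]$, $R$ or $\C[\Lambda]$, then $g$ is a regular sequence in $B$, and $B/(g)$ is regular in codimension three.
\item[(ii)] $\Lambda$ avoids the critical locus of $g\colon\A^{N+1}\to\A^s$.
\end{enumerate}
\end{lem}

\begin{proof}
By \cite[Theorem~A]{AH}, if every nonzero homogeneous element in the span of the $g_i$ has large enough strength, in terms of $s$ and the degrees, then $g$ is a regular sequence and $V(g)$ is regular in codimension $2s+10$. We reach this situation by repeatedly replacing a form of small strength by the forms of lower degree in its decomposition, as in the proof of \cite[Theorem~B]{AH}. The critical locus is a cone that meets $V(g)$ in $\Sing V(g)$, so it has codimension greater than $2s+10$. This gives (ii), and also (i) for $\C[x]$ and $\C[\Lambda]$.

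Let $\Sigma\subset V(g,F)\subset\P^N$ be the locus where $dF,dg_1,\dots,dg_s$ are dependent, and let $\Sigma_0=\Sing V(g)\cup\Sing X$. On $\Sigma\setminus\Sigma_0$ we have $dF=\sum\lambda_idg_i$, where the $\lambda_i$ are $s$ sections of ample line bundles with no common zero. So $\Sigma\setminus\Sigma_0$ contains no complete variety of dimension $s$. Hence $\dim\Sigma\le\dim\Sigma_0+s$, which gives (i) for $R$.
\end{proof}

We call such an algebra $A$ \emph{small}. Each ring $B$ in (i) is a free $A$-module. The fibers of $\Spec B\to\Spec A$ are integral complete intersections, regular in codimension three. By Grothendieck's Lefschetz theorem, their projective closures have class group $\Z H$. So the fibers are factorial and have only constant units.

A \emph{model over $A$} is a normal $\Gm$-variety $Y_0$ with an equivariant projective contraction to $\Spec A$. It defines normal projective varieties
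\[
Y_B=\big(Y_0\times_{\Spec A}(\Spec B\setminus0)\big)/\Gm\longrightarrow\Proj B.
\]
By the properties of the fibers, pullback identifies the equivariant class group of $Y_0$ with $\Cl(Y_B)$. This identification preserves Cartier classes and the relative canonical class. Flat base change gives
\begin{equation}\label{eq:flat}
\bigoplus_{t\in\Z}H^0(Y_B,L+tH)=B\otimes_AH^0(Y_0,L).
\end{equation}
Thus $H^0(Y_B,L)\cong\bigoplus_{j\ge0}(B/(g))_j\otimes H^0(Y_0,L)_{-j}$. In particular, whether a class is effective, or base point free, does not depend on $B$. Since $\dim(B/(g))_j>1$ for $j>0$, an effective divisor with $h^0=1$ is pulled back from $Y_0$.

\begin{defi}
An \emph{$X$-variety} is a normal projective variety $V$ with a rationally connected fibration $\pi\colon V\rat X$. It \emph{descends} if there are a model $Y_0$ over a small algebra and a birational contraction $Y_R\rat V$ compatible with the maps to $X$.
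\end{defi}

We write $H$ also for the strict transform on $V$ of a general hyperplane section. The divisors contracted by $Y_R\rat V$ have $h^0=1$, so they come from $Y_0$. Removing them, we see that for every Weil divisor $L$ on $V$ there is a bigraded $A$-algebra $\mathcal S$ with
\begin{equation}\label{eq:Cox}
\bigoplus_{j\ge0,\ t\in\Z}H^0(V,jL+tH)=R\otimes_A\mathcal S.
\end{equation}

The next lemma explains why descent is so restrictive when $\deg F=N$.

\begin{lem}\label{l:local}
Let $\mathcal S$ be an $A$-algebra essentially of finite type, and put
\[
Z=\Spec(R\otimes_A\mathcal S)\subset\overline Z=\Spec(\C[x]\otimes_A\mathcal S).
\]
Let $z$ be a generic point of $\{x_0=\dots=x_N=0\}$, and assume that $Z$ is klt at $z$. Then $\O_{\overline Z,z}$ is regular of dimension $N+1$, and $Z$ is not terminal at $z$.
\end{lem}

\begin{proof}
Both schemes are flat over $\Spec\mathcal S$ with normal Gorenstein fibers. So $\overline Z$ is normal and $\Q$-Gorenstein at $z$, and $(\overline Z,Z)$ is plt by inversion of adjunction. The divisor $Z$ is cut out by $F\in\fm_z^N$, hence $\lct(\overline Z,\fm_z)>N$. By Krull's theorem the dimension at $z$ is at most $N+1$, so it equals $N+1$.

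Cutting by $N-1$ general elements of $\fm_z$ gives a klt surface germ on which the maximal ideal has threshold greater than $1$. Such a germ is regular, as one sees on the minimal resolution. So $\overline Z$ is regular at $z$. Finally, $Z$ has multiplicity at least $N$ at $z$, so its minimal log discrepancy there is at most $1$ \cite{EM04}.
\end{proof}

\begin{prop}\label{p:structure}
Let $V$ be a terminal $X$-variety of Fano type that descends, and assume that $H$ is $\Q$-Cartier on $V$.
\begin{enumerate}
\item[(i)] The map $\pi\colon V\rat X$ is a morphism.
\item[(ii)] Let $f\colon V\to S$ be a contraction such that $-K_V$ is $f$-ample and $H$ is numerically proportional to $K_V$ over $S$. Then either $\pi$ factors through $f$, or $(\pi,f)$ is birational onto $X\times S$.
\end{enumerate}
\end{prop}

\begin{proof}
(i) Take $L$ ample and Cartier in \eqref{eq:Cox}. The ring is finitely generated. Its spectrum contains $\Spec_V\bigoplus_{j,t\in\Z}\O_V(jL+tH)$ as an open set. This open set is terminal, since \'etale locally it is the product of a torus and an index one cover of $V$. By Lemma~\ref{l:local}, the $x_i$ have no common zero on it.

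(ii) We may assume that $H$ is $f$-ample, as otherwise it is $f$-trivial. In \eqref{eq:Cox}, take for $L$ the pullback of an ample divisor on $S$. There are no sections with $t<0$, so those with $t=0$ lie in $\mathcal S$. Invert them and take the part with $j=0$. This shows that the section ring of $H$ on the generic fiber $V_\eta$ has the form $R\otimes_A\mathcal S'$.

The spectrum of this ring is the cone over a terminal Fano variety, so it is klt, and the $x_i$ cut out its vertex. By Lemma~\ref{l:local}, $\C[x]\otimes_A\mathcal S'$ is a graded polynomial ring in $N+1$ variables over $\C(S)$. The $x_i$ form a system of parameters of degree one, so they generate it. Thus $V_\eta=X_{\C(S)}$.
\end{proof}

Descent also allows us to apply boundedness theorems to varieties of unbounded dimension. For a morphism $T\to X$, we write $T_Q$ for the preimage of the conic $Q$.

\begin{prop}\label{p:polarization}
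Fix $m,\e$. Let $T$ be a $\Q$-factorial terminal $X$-variety of $\e$-Fano type and of relative dimension $m'\le m$, and assume that it descends. Let $\mu\colon T\to G$ be a birational morphism to a projective $\Q$-factorial variety. Then $T$ has a very ample divisor $M$, with $M-H$ base point free, such that
\[
M^{m'+1}\cdot T_Q\quad\text{and}\quad\sum_{D\ \mu\text{-exceptional}}(1+a_D(G))\,D\cdot M^{m'}\cdot T_Q
\]
are bounded.
\end{prop}

\begin{proof}
By Proposition~\ref{p:structure}(i), and by \eqref{eq:Cox} for an ample $L$, we have $T=T_R$ for a model $T_0$ over $A$. Write $T_\P\to\P^N$ and $T_\Lambda\to\Lambda$ for the other two varieties that it defines. Then $T$ and $T_\Lambda$ are the preimages of $X$ and $\Lambda$ in $T_\P$. The variety $T_\Lambda$ has bounded dimension.

We show that $T_\Lambda$ is of $\e$-Fano type. Write the boundary of $T$ as $\frac1k\operatorname{div}\sigma$, with $k\ge2$ and $\sigma\in H^0(T,-kK_T)$. Expand $\sigma=\sum h_i\otimes\sigma_i$ in a homogeneous basis $h_i$ of $R$ over $A$. The $\sigma_i$ generate an ideal $\fa$ on $T_0$, whose pullback to $T$ contains $\sigma$. Every fiber of $\Spec R\to\Spec A$ has smooth points, so $(T_0,\fa^{1/k})$ is $\e$-lc. By Lemma~\ref{l:AH}(ii) and Bertini's theorem on $T_\P$, so is $(T_\Lambda,\fa^{1/k})$. The products of the $\sigma_i$ with forms of degree $\deg h_i$ on $\Lambda$ span a linear system with base ideal $\fa$. Its class corresponds to $-kK_T$, so it is big and equal to $-k(K_{T_\Lambda}+(\dim\Lambda)H)$. A general member divided by $k$, together with a general $\Q$-divisor in the class $(\dim\Lambda)H$, gives the required boundary.

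The semiample cones of $T$ and $T_\Lambda$ agree, so $\mu$ corresponds to a birational morphism $T_\Lambda\to G_\Lambda$. The exceptional divisors correspond by \eqref{eq:flat}, since they are the primes $D$ that are fixed in $|\mu^*L+D|$ for all ample $L$. It follows that $G_\Lambda$ is $\Q$-factorial. Writing $H=\mu^*\mu_*H-\sum h_DD$ with $h_D\ge0$, we find
\[
a_D(G_\Lambda)=a_D(G)+h_D\dim\Lambda\ge a_D(G).
\]

Apply Theorem~\ref{t:bdd} first to $G_\Lambda$, and then to $T_\Lambda\to G_\Lambda$. We get a very ample divisor $M_0$ on $T_\Lambda$ for which the graph of this morphism has bounded degree. So the exceptional locus and the relative canonical divisor have bounded degree. So does $H$, as $-K_{T_\Lambda}-H$ is big. On $T$, the class $M_0$ is base point free and very ample over $X$. Take $M=M_0+H$. The required numbers can be computed in $T_\P$, where $Q$ is equivalent to twice a line of $\Lambda$.
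\end{proof}

\section{Fibrations of Fano type}\label{s:fib}

We first treat split fibrations. If every divisor of degree one on $X$ were lc, the next statement would follow from inversion of adjunction, as in \cite{Puk05}. That condition already fails for the Fermat hypersurface, so a global argument is needed.

\begin{prop}\label{p:split}
Fix $m,\e$. Let $V$ be a terminal variety of $\e$-Fano type, and let $f\colon V\to S$ be a contraction with $-K_V$ $f$-ample and $\dim S\le m$. Assume that no divisor of $V$ maps into a subset of codimension two in $S$. Then every birational map $V\rat X\times S$ over $S$ is an isomorphism in codimension one.
\end{prop}

\begin{proof}
Corollary~\ref{c:base} gives the assertion over the generic point of $S$. Call a prime divisor $D\subset S$ \emph{bad} if some divisor $E\subset V$ over $D$ is different from $X\times D$. We must show that there are no bad divisors. For each bad $D$, choose such an $E$, and put
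\[
v=\val_E,\qquad a=a_v(X\times S),\qquad r=v(X\times D).
\]

\emph{Step 1.} For $k\gg0$, take a general member of $|-kK_V-H|$ over $S$, add a general hyperplane section, and divide by $k$. The resulting pair on $V$ is canonical, with log canonical class trivial over $S$. Let $\Theta$ be the transform on $X\times S$ of the first summand. It has degree $1-1/k$ on the fibers. Since $E$ has log discrepancy $1$ and $X\times D$ has log discrepancy at least $1$, we get $v(\Theta)\ge a-1$.

Suppose that the center of $v$ has relative dimension at least $\delta+2$ over $D$. The multiplicity bound and inversion of adjunction along $X\times D$ then give $v(\Theta)\le(1-1/k)(a-r)<a-1$, a contradiction. So the center has smaller dimension, and $a\ge n/2$ by Lemma~\ref{l:count}(i). In the same way, Proposition~\ref{p:lct}(i) gives $v(\Theta)\le(1+\alpha)(a-r)$ with $\alpha=o(1)$. Hence
\[
r\le\beta a,\qquad\text{where }\beta=\alpha+2/n=o(1).
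\]

\emph{Step 2.} Let $\D$ be the given boundary on $V$. Its crepant transform on $X\times S$ has the form $\D^h+\sum(1-a_D)\,X\times D$, where $\D^h\ge0$ is horizontal. Write $\D^h\sim_\Q H+P$, with $P$ a divisor on $S$. If $D$ is not bad, then $a_D\le1$. If $D$ is bad, then $1\ge a-v(\D^h)+r(a_D-1)$. Since $a_D>0$ and $v(\D^h)\le(1+\alpha)(a-r)$, this gives
\begin{equation}\label{eq:bad}
v(\D^h)\ge(1-2\beta)a,\qquad a_D-1\le\beta a/r.
\end{equation}
Put $\Xi=\beta\sum_{D\text{ bad}}(a/r)D$. Its nonzero coefficients are at least $1$, and $-K_S-P+\Xi$ is pseudoeffective. Restricting to $\{x\}\times S$ for a general $x\in X$ gives an $\e$-lc sub-pair $(S,\D_S-\Xi)$, with $\D_S\ge0$ and trivial log canonical class.

\emph{Step 3.} Let $\kappa=\e/10$ and $\lambda=1+\kappa$; we may take $\e$ rational. Replace $S$ for the moment by a smooth alteration, \'etale over the generic points of the bad divisors, on which $\lambda P$ is $\Q$-linearly equivalent to a Cartier divisor $L$. The sheaf
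\[
\cF=\mathrm{pr}_{S*}\big(\O(H+L)\otimes\J(\lambda\D^h)\big)\subset H^0(X,H)\otimes\O_S(L)
\]
has full rank $N+1$, by Proposition~\ref{p:lct}(ii). It is weakly positive \cite{Fuj17}, because $H+L-K_X-\lambda\D^h\sim_\Q(2-\lambda)H$ is semiample. So $\det\cF$ is pseudoeffective.

At the generic point of a bad divisor $D=\{t=0\}$, choose a basis $\ell_0,\dots,\ell_N$ of $H^0(X,H)\otimes\O_{S,D}$ such that the $t^{k_i}\ell_i$ form a basis of $\cF$. By Lemma~\ref{l:count}(ii) and inversion of adjunction, at least half of the $\ell_i$ have $v(\ell_i)\le4a/N$. For these, \eqref{eq:bad} gives
\[
k_ir>\lambda v(\D^h)-a-v(\ell_i)\ge\kappa a/2.
\]
Pushing $\det\cF$ forward to the original $S$, we find that $\lambda P-\frac{\kappa}{4\beta}\Xi$ is pseudoeffective. Hence so is $-K_S-\big(\frac{\kappa}{8\beta}-1\big)\Xi$. The variety $S$ is of Fano type, being the image of $V$ under a contraction. Lemma~\ref{l:sub} now forces $\Xi=0$.
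\end{proof}

We come to the main inductive step. Consider the following statement, in which the bounds, and the required smallness of $(\delta+\nu+2)/N$, depend on $m$ and $\e$.

\smallskip
\noindent $(\mathrm D_m)$\quad \emph{For each $\e$, every $X$-variety of $\e$-Fano type and relative dimension at most $m$ descends, and each of its prime divisors has center of codimension at most one on $X$.}

\begin{prop}\label{p:fib}
Assume $(\mathrm D_{m-1})$. Let $V$ be an $X$-variety of $\e$-Fano type and relative dimension at most $m$. Suppose that $V\rat X$ factors through a contraction $V\to G$ with $\dim G<\dim V$. Then the conclusion of $(\mathrm D_m)$ holds for $V$.
\end{prop}

\begin{proof}
We may assume that the relative dimension of $V$ is $m$. We allow ourselves to decrease $\e$ by a bounded factor.

\emph{Step 1: a bounded fibration over a curve.} After small modifications, $V$ and $G$ are $\Q$-factorial. Replace $V$ by a terminal model. We can then choose an $\e$-lc boundary $\D\sim_\Q-K_V$ with $a_E(V,\D)>1$ for all exceptional $E$. We take it to contain a general big semiample $\Q$-divisor, and the pullback of a general ample $\Q$-divisor on $G$.

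Apply \eqref{eq:base} to $\D$ without this last summand. We get a log Fano pair $(G,\D_G)$ whose log discrepancies are bounded away from zero. Let $T\to G$ be a terminal model of it. By \eqref{eq:base}, every prime divisor of $V$ has center of codimension at most one on $T$. We call valuations with this property \emph{visible}. By $(\mathrm D_{m-1})$, visible valuations have center of codimension at most one on $X$. It remains to show that $V$ descends.

By $(\mathrm D_{m-1})$ and Proposition~\ref{p:structure}, the map $T\to X$ is a morphism. Let $M$ be as in Proposition~\ref{p:polarization}, and let $\Gamma\subset T_Q$ be a curve cut out by very general members of $|M|$. It has bounded degree and genus. It meets every given divisor of $T$ transversally, and avoids every given subset of codimension two.

Let $p\colon Y\to V$ be a log resolution with a morphism $f\colon Y\to T$ that factors through a resolution $\widetilde T$ of $T$. Let $\D_Y$ be the crepant pullback of $\D$, and put $Y_\Gamma=f^{-1}(\Gamma)$. Since $K_{Y_\Gamma}+\D_Y^+\sim_\Q\D_Y^-$ over $\Gamma$, a minimal model program for $(Y_\Gamma,\D_Y^+)$ over $\Gamma$ contracts only components of $\D_Y^-$. It ends with an $\e$-lc pair $(V_\Gamma,\D^+)$ on which $\D_Y^-$ has become a combination of fibers $\sum d_Pf^*P$.

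Suppose that $P$ lies on a prime divisor $D\subset T$. If $D$ is not exceptional over $G$, then some component of the fiber comes from a divisor of $V$, and so $d_P=0$. In any case $d_P\le b_D\le a_D(G)$, because $(V_\Gamma,\D^+)$ is klt. By Proposition~\ref{p:polarization}, the sum $\sum\lceil d_P\rceil$ is bounded. Hence Theorem~\ref{t:bdd} applies to $(V_\Gamma,\D^+)\to\Gamma$. Each visible valuation $v$ induces a valuation over $V_\Gamma$, and $a_v(V_\Gamma,\D^+)\le a_v(V,\D)$.

\emph{Step 2: moderate divisors.} Call a divisor on $Y$, or on a higher resolution, \emph{moderate} if the pushforward to $V_\Gamma$ of its restriction to $Y_\Gamma$ has degree bounded above. A rational function is moderate if its polar divisor is. The divisors $H$, $M$, $\pm K_Y$ and $\pm f^*K_{\widetilde T}$ are moderate, and so is $\lceil j\D_Y^-\rceil$ for bounded $j$. We record three properties.

(a) \emph{If $L$ is moderate, then $h^0(Y_Q,jL)\le Cj^{m+1}$ for all $j\ge1$, with $C$ bounded.} Let $\Phi$ be a general fiber of $Y_Q\to T_Q$. Restricting over general curves $\Gamma$ through its image, we see that a nonzero section of $jL$ vanishes to order $O(j)$ along $\Phi$. If such a section exists, we also see that $h^0(\Phi,jL)=O(j^{\dim\Phi})$. Now filter by the order of vanishing along $\Phi$, whose normal bundle is trivial.

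(b) \emph{If $L$ is moderate and adjoint, then for a bounded $c$, boundedly many rational sections of $f_*\O_Y(L+cM)$ are regular and generate it at all points of codimension at most one of $T$.} The fibers of $T\to X$ over points of codimension at most one have dimension at most $m$. By Koll\'ar vanishing and regularity, $f_*\O_Y(L+(m+1)M)$ is generated over these points by its direct image on $X$. By (a) and Lemma~\ref{l:nef}, that direct image has bounded rank and bounded degree on $Q$. Apply Theorem~\ref{t:gen}, and use that $M-H$ is base point free. In codimension one, it suffices to take one more general section than the rank.

(c) \emph{Suppose that boundedly many moderate functions $y_i$ generate $\C(Y)$ over $\C(X)$. Then the image of $Y$ in $X\times\P^r$ is defined, over the generic point of $X$, by a Chow form with coefficients in a small algebra.} The Chow form has bounded degree in its variables. Its coefficients can be taken to be coprime elements of $R$ of a common degree $h$. Then $2h=\O(1)^{m+1}\cdot Y_Q$, which is bounded by (a). Apply Lemma~\ref{l:AH}. The algebra can be taken to contain any small algebra chosen earlier.

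\emph{Step 3: a first model.} Let $V_\eta$ be the generic fiber of $V\to G$. By Theorem~\ref{t:bdd}, there are bounded $k_0$ and $l$ such that $|-k_0K_{V_\eta}|$ is birational and $(V_\eta,(1+1/l)\D)$ is klt. Let $\fb$ be the base ideal of this linear system. Let $\D^\flat$ be the part of $(\D_Y+p^*\D/l)^+$ that is horizontal over $T$. On the generic fiber, $K_Y+\D^\flat$ is equivalent to $-p^*K_V/l$ plus an effective exceptional divisor.

The direct images of multiples of $K_{Y/\widetilde T}+\D^\flat$ are weakly positive \cite[Theorem~1.1]{Fuj17}. So for sufficiently divisible $j$, the linear system $|j(K_{Y/\widetilde T}+\D^\flat+M)|$ induces on $V_\eta$ a system whose base ideal contains $\fb^{j/k_0l}$. Let $j\Theta_0$ be a general member. Then $\J(V_\eta,\D+k_0l\Theta_0)\supset\fb$. Put
\[
\Theta=\Theta_0-\D^\flat+(1+1/l)\D_Y\sim_\Q-K_Y/l+M-f^*K_{\widetilde T}.
\]
We regard $\Theta$ as the divisor of a rational $\Q$-section of the class on the right, so that it is defined on every higher resolution. On a log resolution, the divisor
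\[
L=-k_0K_Y+k_0l(M-f^*K_{\widetilde T})-\lfloor\D_Y+k_0l\Theta\rfloor
\]
is adjoint. The horizontal $p$-exceptional divisors are contracted on $V_\Gamma$, so $\Theta\ge-2\D_Y^-$ there. Thus $L$ is moderate. Its sections on the generic fiber include $H^0(V_\eta,-k_0K_{V_\eta})$.

Take the sections given by (b) for $L$. Take also boundedly many sections of $M$ that embed $T$ over the points of codimension at most one of $X$. Apply (c) to their Segre product. The Chow form defines an invariant subvariety of $\Spec A\times\P^r$ of bounded degree. Resolve it functorially, and call the result $Y_0$. As the subvariety lies in a bounded family, the resolution is the blowup of an invariant ideal with generators of bounded degree.

Put $Y_b=(Y_0)_R$. Over the complement of a subset of codimension two in $X$, the variety $Y_b$ is smooth and maps to $T$. It has a very ample divisor $M'$ that is moderate and comes from $Y_0$. We may assume that $Y$ dominates $Y_b$. Let $\D_b$ be the pushforward of $\D_Y$ to $Y_b$.

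We claim that there is a bounded $C$ such that
\begin{equation}\label{eq:Izumi}
a_v(Y_b)\le C\,a_v(V,\D)\quad\text{for every visible }v.
\end{equation}
On a common resolution of $Y_\Gamma$ and $V_\Gamma$, both $M'$ and the strict transform of $\D^+$ are dominated by bounded multiples of the hyperplane class of $V_\Gamma$. So over $\Gamma$, the divisor $\D_b^+$ has bounded $M'$-degree. It is therefore dominated by an effective $\Q$-divisor $\Theta'$ equivalent to a bounded multiple of $M'$. Since $M'$ is nef, the negativity lemma shows that $v(\Theta')$ is at most the value of $v$ on the pushforward of $\Theta'$ to $V_\Gamma$. By Theorem~\ref{t:bdd}, this value is $O(a_v(V,\D))$. As $a_v(Y_b)=a_v(V,\D)+v(\D_b)$, the claim follows.

\emph{Step 4: the divisors of $V$.} Fix a bounded integer $k>\max\{2C,2/\e\}$. On the smooth locus of $Y_b$, consider the fractional ideal $\J=\J((k+1)\D_b)$. The divisor
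\[
L'=-kK_Y-\lfloor(k+1)\D_Y\rfloor+(m+1)M'
\]
is adjoint and moderate. Its direct image on $Y_b$ is $\O(-kK_{Y_b}+(m+1)M')\otimes\J$. By Nadel vanishing and regularity, this sheaf is relatively generated over the points of codimension at most one of $T$. By (b), after a twist by $cM$ it is generated over these points by boundedly many sections $\sigma_j$.

Choose a rational section $\sigma_0$ of $-kK_{Y_b}+(m+1)M'+cM$ that comes from $Y_0$. We build it from coordinate sections of $M$ and $M'$, and from a relative volume form $dy_1\wedge\dots\wedge dy_m$; we may assume that $x_0\in A$, to account for $K_X=-H$. The zeros and poles of $\sigma_0$ are moderate, so the functions $\sigma_j/\sigma_0$ are moderate. Add them to the coordinates of Step~3 and apply (c) again. After enlarging $A$, the ideal $\J$ comes from a model over $A$, at all points that lie over points of codimension at most one of $T$.

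Let $Y_0'$ be an equivariant log resolution of that ideal, dominating $Y_0$, and put $Y'=(Y_0')_R$. Near the centers of visible valuations, $Y'$ is a log resolution of $(Y_b,\J)$. Its normal crossing divisor $\Sigma$ and all the strata of $\Sigma$ are pulled back from $Y_0'$.

By the definition of multiplier ideals and by subadditivity,
\[
(k+1)v(\D_b)-a_v(Y_b)<v(\J)\le(k+1)v(\D_b).
\]
Put $a_v^\sharp=a_v(Y_b)-v(\J)/k$. Using \eqref{eq:Izumi}, we obtain for visible $v$
\[
\tfrac12a_v(V,\D)\le a_v^\sharp\le(1+\tfrac1k)a_v(V,\D).
\]
So the visible components of $\Sigma$ have $a^\sharp\ge\e/2$. Consequently, a visible divisor that is exceptional over $Y'$ and is not toroidal for $(Y',\Sigma)$ has $a^\sharp\ge1+\e/2$. On the other hand, every prime divisor of $V$ has $a^\sharp\le1+1/k<1+\e/2$.

The finitely many divisors of $V$ that are exceptional over $Y'$ are therefore toroidal. An equivariant toroidal modification of $Y_0'$ extracts them all. Thus $V$ descends.
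\end{proof}

\section{Proof of Theorem~\ref{t:main}}

We use the Sarkisov program \cite{HM13} in the form of \cite[Definition~3.1 and Theorem~4.28]{BLZ}. A link between Mori fiber spaces $Y_1\to S_1$ and $Y_2\to S_2$ takes place over a base $Z$. It involves varieties $W_1,W_2$ of relative Picard number two that are isomorphic in codimension one. For each $i$, either $W_i\to Y_i$ is a divisorial contraction and $S_i=Z$, or else $W_i=Y_i$.

The $W_i$ are relative Mori dream spaces with relatively big anticanonical class, and every relative minimal model program on them has terminal output. In particular, a $(-K)$-minimal model program contracts no divisor. So the general fiber $W_z$ of $W_1\to Z$ is isomorphic in codimension one to a terminal weak Fano variety, and it is of $\frac12$-Fano type.

\begin{proof}[Proof of Theorem~\ref{t:main}]
We prove the theorem together with $(\mathrm D_m)$, by induction on $m$. For $m=0$, both follow from Corollary~\ref{c:base}. Assume both for $m-1$, and let $Y$ be an $X$-variety of relative dimension $m$.

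A minimal model program over $X$ produces a vertical Mori fiber space birational to $Y$. It is therefore enough to consider a link in which $Y_1\to S_1$ is vertical or split, and to show that the same holds for $Y_2\to S_2$. This is clear if $\C(X)\subset\C(Z)$. We claim that in all other cases $W_z$ is an $X$-variety that descends.

Suppose first that $Y_1\to S_1$ is split. If $\dim Z=\dim S_1$, then $W_z$ is birational to $X$, and Corollary~\ref{c:base} applies. Otherwise $W_1=Y_1$. No divisor of a Mori fiber space maps into codimension two in the base. So by Proposition~\ref{p:split}, $W_z$ is isomorphic in codimension one to $X\times S_{1,z}$. In both cases $W_z$ descends, with $A=\C$.

Suppose next that $Y_1\to S_1$ is vertical and $\C(X)\not\subset\C(Z)$. Then $\dim Z<\dim S_1$ and $W_1=Y_1$. The map $S_1\to Z$ has rationally connected general fibers. Hence it factors birationally as a tower of Mori fiber spaces
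\[
S_1=T_0\rat T_1\rat\cdots\rat T_k=Z.
\]
Let $i$ be the last index with $\C(X)\subset\C(T_i)$. Then $T_i$ is an $X$-variety of relative dimension less than $m$. By induction, it is birational to $X\times T_{i+1}$. By \cite{GHS}, the composite $S_1\rat X\times T_{i+1}\rat X\times Z$ is a rationally connected fibration. So $S_{1,z}$ and $W_z$ are $X$-varieties. Proposition~\ref{p:fib}, applied to $W_z\to S_{1,z}$, proves the claim.

The fiber $Y_{2,z}$ is a birational contraction of $W_z$, so it descends too. Apply Proposition~\ref{p:structure}(ii) to $Y_{2,z}\to S_{2,z}$. It shows that $\pi$ either contracts the general fiber of $Y_2\to S_2$, or maps it birationally onto $X$. This proves the theorem for $m$.

It remains to prove $(\mathrm D_m)$. Let $V$ be an $X$-variety of $\e$-Fano type and relative dimension $m$. We may replace it by a terminal model. A $K_V$-minimal model program ends with a Mori fiber space $V'\to S$, which we now know to be vertical or split. If it is vertical, put $G=S$. If it is split, then $V'$ is isomorphic in codimension one to $X\times S$ by Proposition~\ref{p:split}, and we put $G=X$. In either case $V\rat G$ is a rational contraction with $\dim G<\dim V$. It becomes a morphism on a small modification of $V$, and Proposition~\ref{p:fib} applies.

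For a given $m$, the proof of the theorem invokes the earlier statements for only finitely many values of their constants. So a single $\gamma_m>0$ suffices.
\end{proof}

\begin{thebibliography}{BCHM}

\bibitem[Amb04]{Amb04} F. Ambro, \emph{Shokurov's boundary property}, J. Differential Geom. 67 (2004).

\bibitem[AH20]{AH} T. Ananyan and M. Hochster, \emph{Small subalgebras of polynomial rings and Stillman's conjecture}, J. Amer. Math. Soc. 33 (2020).

\bibitem[BMS16]{BMS} A. Bayer, E. Macr\`\i{} and P. Stellari, \emph{The space of stability conditions on abelian threefolds, and on some Calabi--Yau threefolds}, Invent. Math. 206 (2016).

\bibitem[BMT14]{BMT} A. Bayer, E. Macr\`\i{} and Y. Toda, \emph{Bridgeland stability conditions on threefolds I}, J. Algebraic Geom. 23 (2014).

\bibitem[Bir19]{Bir19} C. Birkar, \emph{Anti-pluricanonical systems on Fano varieties}, Ann. of Math. 190 (2019).

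\bibitem[Bir21]{Bir21} C. Birkar, \emph{Singularities of linear systems and boundedness of Fano varieties}, Ann. of Math. 193 (2021).

\bibitem[Bir22]{Bir22} C. Birkar, \emph{Boundedness of Fano type fibrations}, arXiv:2209.08797.

\bibitem[Bir23]{Bir23} C. Birkar, \emph{Singularities on Fano fibrations and beyond}, arXiv:2305.18770.

\bibitem[BCHM10]{BCHM} C. Birkar, P. Cascini, C. Hacon and J. McKernan, \emph{Existence of minimal models for varieties of log general type}, J. Amer. Math. Soc. 23 (2010).

\bibitem[BLZ21]{BLZ} J. Blanc, S. Lamy and S. Zimmermann, \emph{Quotients of higher dimensional Cremona groups}, Acta Math. 226 (2021).

\bibitem[CP16]{CP16} J.-L. Colliot-Th\'el\`ene and A. Pirutka, \emph{Hypersurfaces quartiques de dimension 3: non-rationalit\'e stable}, Ann. Sci. \'Ec. Norm. Sup\'er. 49 (2016).

\bibitem[dF13]{dF13} T. de Fernex, \emph{Birationally rigid hypersurfaces}, Invent. Math. 192 (2013); erratum, 203 (2016).

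\bibitem[dF17]{dF17} T. de Fernex, \emph{Birational rigidity of singular Fano hypersurfaces}, Ann. Sc. Norm. Super. Pisa 17 (2017); arXiv:1208.6073.

\bibitem[dFEM04]{dFEM} T. de Fernex, L. Ein and M. Musta\c t\u a, \emph{Multiplicities and log canonical threshold}, J. Algebraic Geom. 13 (2004).

\bibitem[EM04]{EM04} L. Ein and M. Musta\c t\u a, \emph{Inversion of adjunction for local complete intersection varieties}, Amer. J. Math. 126 (2004).

\bibitem[FL21]{FL21} S. Feyzbakhsh and C. Li, \emph{Higher rank Clifford indices of curves on a K3 surface}, Selecta Math. 27 (2021).

\bibitem[FT21]{FT21} S. Feyzbakhsh and R. Thomas, \emph{An application of wall-crossing to Noether--Lefschetz loci}, Q. J. Math. 72 (2021).

\bibitem[Fuj17]{Fuj17} O. Fujino, \emph{Notes on the weak positivity theorems}, Adv. Stud. Pure Math. 75 (2017).

\bibitem[GX26]{GX26} T. Gong and S. Xu, \emph{Irrationality of the first stabilization of a complex smooth cubic threefold}, arXiv:2609.21642.

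\bibitem[GHS03]{GHS} T. Graber, J. Harris and J. Starr, \emph{Families of rationally connected varieties}, J. Amer. Math. Soc. 16 (2003).

\bibitem[HM13]{HM13} C. Hacon and J. McKernan, \emph{The Sarkisov program}, J. Algebraic Geom. 22 (2013).

\bibitem[HPS18]{HPS} C. Hacon, M. Popa and C. Schnell, \emph{Algebraic fiber spaces over abelian varieties: around a recent theorem by Cao and P\u aun}, Contemp. Math. 712 (2018).

\bibitem[IM71]{IM71} V. Iskovskikh and Yu. Manin, \emph{Three-dimensional quartics and counterexamples to the L\"uroth problem}, Mat. Sb. 86 (1971).

\bibitem[Kaw81]{Kaw81} Y. Kawamata, \emph{Characterization of abelian varieties}, Compositio Math. 43 (1981).

\bibitem[Kol86]{Kol86} J. Koll\'ar, \emph{Higher direct images of dualizing sheaves I, II}, Ann. of Math. 123, 124 (1986).

\bibitem[Kol96]{Kol96} J. Koll\'ar, \emph{Rational curves on algebraic varieties}, Springer, 1996.

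\bibitem[Lan04]{Lan04} A. Langer, \emph{Semistable sheaves in positive characteristic}, Ann. of Math. 159 (2004).

\bibitem[Laz04]{Laz04} R. Lazarsfeld, \emph{Positivity in algebraic geometry I, II}, Springer, 2004.

\bibitem[LZ21]{LZ21} Y. Liu and Z. Zhuang, \emph{Birational superrigidity and K-stability of singular Fano complete intersections}, Int. Math. Res. Not. (2021); arXiv:1803.08871.

\bibitem[Mac14]{Mac14} E. Macr\`\i, \emph{A generalized Bogomolov--Gieseker inequality for the three-dimensional projective space}, Algebra Number Theory 8 (2014).

\bibitem[Puk02]{Puk02} A. Pukhlikov, \emph{Birationally rigid Fano hypersurfaces}, Izv. Math. 66 (2002).

\bibitem[Puk05]{Puk05} A. Pukhlikov, \emph{Birational geometry of Fano direct products}, Izv. Math. 69 (2005).

\bibitem[Sch19]{Sch19} S. Schreieder, \emph{Stably irrational hypersurfaces of small slopes}, J. Amer. Math. Soc. 32 (2019).

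\bibitem[Suz17]{Suz17} F. Suzuki, \emph{Birational rigidity of complete intersections}, Math. Z. 285 (2017).

\bibitem[Tot16]{Tot16} B. Totaro, \emph{Hypersurfaces that are not stably rational}, J. Amer. Math. Soc. 29 (2016).

\bibitem[TZ26]{TZ26} Y. Tschinkel and Z. Zhang, \emph{Universal torsors over quartic del Pezzo surfaces and stable rationality}, arXiv:2608.20029.

\bibitem[Zhu20]{Zhu20} Z. Zhuang, \emph{Birational superrigidity and K-stability of Fano complete intersections of index 1}, Duke Math. J. 169 (2020).

\end{thebibliography}

\end{document}
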